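# The maximum of the planar loop-soup occupation field, and the Erdős–Taylor limit law

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $D=(-N,N)^2\cap\mathbb Z^2$ and $n=\log N$. Our continuous-time walk crosses each edge at rate $1/(2\pi)$, so its holding times have mean $\pi/2$. Write $G_B$ for its Green function in $B$.

For $\theta>0$, let $\ell$ be the occupation field of the random walk loop soup of intensity $\theta$ in $D$, so that
$$E e^{-\langle \ell,F\rangle}=\det(I+G_DF)^{-\theta}\qquad(F\ge0).$$
When $2\theta$ is an integer, $2\ell$ is the squared norm of a discrete Gaussian free field (GFF) with $2\theta$ components. For $\theta=0$, let $\ell$ instead be the local time of the walk started at $0$ and stopped on leaving $D$. The *height* of a site is
$$\eta(x)=\frac{\ell(x)}n-2n+(2-\theta)\log n .$$

**Theorem 1.** For every $\theta\ge0$ there is a random variable $Z_\theta$, almost surely in $(0,\infty)$, such that
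$$\lim_{N\to\infty}P\big(\max_D\eta\le t\big)=E\exp(-Z_\theta e^{-t}),\qquad t\in\mathbb R .$$

**Theorem 2.** Consider discrete-time simple random walk on $\mathbb Z^2$ started at $0$.

(a) Let $\xi_N^*$ be the largest number of visits to a site before the walk leaves $D$. There is $\hat c\in(0,\infty)$ such that
$$P\Big(\frac{\pi\xi_N^*}{2n}-2n+2\log n\le t\Big)\to E\exp(-\hat cZ_0e^{-t}).$$

(b) Let $T_m^*$ be the largest number of visits to a site in the first $m$ steps. There is a random variable $Z_*$, almost surely in $(0,\infty)$, such that
$$P\Big(\frac{\pi T_m^*}{\log m}-\log m+2\log\log m\le t\Big)\to E\exp(-Z_*e^{-t}).$$

**Previous results.** For loop soups, Aïdékon, Berestycki, Jego and Lupu [2] found the scaling limit of the subcritical thick points, which gives the leading order $2n^2$ of the maximum. To my knowledge, sharp results existed only in the scalar Gaussian case $\theta=1/2$, where Bramson, Ding and Zeitouni [5] proved the limit law for the maximum of the GFF. The analogue for multidimensional branching Brownian motion is due to Kim, Lubetzky and Zeitouni [10].

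For the walk, Dembo, Peres, Rosen and Zeitouni [6] proved the conjecture $T_m^*\sim\pi^{-1}\log^2m$ of Erdős and Taylor [8]. Rosen [15] proved tightness for a Brownian analogue. Limit laws were known on regular trees [4, 1]. The recent planar limit laws [7, 13, 17] concern cover times, the opposite extreme.

Theorem 2(a) gives the centering and the form of the limit conjectured by Jego [9]. He also predicts that $Z_0$ is a multiple of the mass of critical Brownian multiplicative chaos. I do not prove that identification.

**Method.** The starting point is the idea used by Biskup and Louidor [4] on the tree. One conditions on the position and value of a maximum, which leaves a ballot problem along a spine. One then conditions on a coarse level, which turns the distribution function into a Laplace transform.

The plane has no Markov property for local times. However, after the first conditioning, the excursions from the maximizer can be coupled with a GFF *pinned at that point*. This gives a Brownian spine for every $\theta$. Entropic repulsion, as in [3, 5], absorbs the coupling errors.

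## 2. Preliminaries

Constants $c,C$ may depend on $\theta$ and on fixed parameters, but not on $N$. An event is *negligible* if its probability is $O(n^{-p})$ for every $p$. Put $u_N(t)=n(2n-(2-\theta)\log n+t)$. For fixed $\alpha>0$, we have $u_{\alpha N}(t)=u_N(t+4\log\alpha+o(1))$.

### Potential theory

We use the following standard facts [11]. Let $a$ be the potential kernel, normalized so that $a(y)=\log|y|+c_0+O(|y|^{-2})$, where $c_0>1$. Then $G_B(y,z)+a(y-z)$ is the mean of $a(\cdot-z)$ at the exit point from $B$ of the walk started at $y$.

For a lattice rectangle $B$ and points at distance at least $c\operatorname{diam}B$ from $B^c$,
$$G_B(y,z)=\log\frac{\operatorname{diam}B}{|y-z|\vee1}+O(1),\tag{2.1}$$
and $G_B(y,z)+a(y-z)$ has Lipschitz constant $O(1/\operatorname{diam}B)$. The upper bound in (2.1) holds throughout $B$.

If $B/N$ converges, then $G_B(y,z)+a(y-z)-n$ converges locally uniformly in $(y/N,z/N)$. So do the ratios $H_B(y,z')/H_B(z,z')$ of exit probabilities, when $z'/N$ converges to a boundary point other than a corner. Finally,
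$$G_{B\setminus x}(y,z)=G_B(y,z)-G_B(y,x)G_B(x,z)/G_B(x,x).$$

### Scales

Set
$$r_j=Ne^{-j},\quad j_*=\lfloor n-n^{1/10}\rfloor,\quad w=n-j_*,\quad \gamma=\tfrac1{20},\quad f_j=\min(j,n-j)^\gamma .$$
Scale indices always lie in $[1,j_*]$, so $f_j\ge j^{1/200}$. Let $V=\{a\le w\}$ and $V^+=\{a\le w+1\}$.

For each $j$, tile the plane by the squares of the grid of mesh $r_j/10$. Attach to every tile an independent uniform variable on $[0,1]$; these serve only to exclude atoms. Take the tile ten steps to the right of the one containing $x$. Let $\sigma_j^x$ be the uniform probability on its lattice points, and $\omega_j^x$ its uniform variable. This tile is at $\ell^\infty$-distance between $0.9r_j$ and $1.1r_j$ from $x$.

Writing $G^\circ_B(y)=G_B(y,y)$, define the *depth* $d_j^x$ by
$$X_j^x=\langle\ell-\theta G_D^\circ,\sigma_j^x\rangle+\omega_j^x,\qquad d_j^x=j-\frac{X_j^x}{2j}.$$

A *window* $(B,x)$ is a rectangle $B\subset D$ with a point satisfying $\operatorname{dist}(x,B^c)\ge c\operatorname{diam}B$. Constants may depend on this $c$. An index $j$ is *admissible* if $2r_j\le\operatorname{dist}_\infty(x,B^c)$. The square $B_j(x)=\{|z-x|_\infty\le2r_j\}$ contains the supports of $\sigma_i^x$ for $i\ge j$ and avoids those with $i<j$.

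### Conditioning on one site

Let $L^B$ be the occupation field of the Poisson process of excursions from $x$ to $x$ within $B$, run until the time spent at $x$ is $u$. If $B'\subset B$, then $L^{B'}$ and $L^B-L^{B'}$ are independent.

A *leg* is a Doob transform of the walk in $B\setminus x$ by a positive harmonic function, with any initial law. A *remainder* is the sum of the occupation fields of boundedly many independent legs and, if $\theta>0$, an independent soup in $B\setminus x$. We use two classical facts [12, 14].

* Given $\ell(x)=u>0$, we have $\ell=L^D+W$ with $W$ an independent remainder. For the soup, $W$ comes from the loops avoiding $x$. For the walk, it comes from the path before the first and after the last visit to $x$.
* (Generalized second Ray–Knight theorem.) Let $h$ be a GFF in $B\setminus x$, independent of $L^B$. Let $\phi$ be a GFF in $B$ conditioned on $\phi(x)=\sqrt{2u}$. They can be coupled so that
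$$L^B+\tfrac12h^2=\tfrac12\phi^2.\tag{2.2}$$

**Lemma 3.** Let $W$ be a remainder for a window, and put $Y_j=\langle W-\theta G^\circ_D,\sigma_j^x\rangle+\omega_j^x$. For admissible $j$,
$$P(|Y_j|>zj)\le Ce^{-cz}\qquad(z\ge0).\tag{2.3}$$
Outside a negligible event, $W\le w^3$ on $x+V^+$.

*Proof.* With $\sigma=\sigma_j^x$, (2.1) gives
$$\max_y\sum_zG_D(y,z)\sigma(z)\le j+C,\qquad \operatorname{tr}(G_D\sigma)^p\le(j+C)^p\quad(p\ge2).\tag{2.4}$$
The trace bound follows from its case $p=2$. By Harnack's inequality, the harmonic function defining a leg has bounded ratios on the tile. Kac's moment formula therefore bounds the $p$-th moment of the leg's $\sigma$-average by $p!(Cj)^p$.

The soup's contribution to $Y_j$ has mean $O(j)$ and higher cumulants $\theta(p-1)!\operatorname{tr}(G_{B\setminus x}\sigma)^p$. This proves (2.3).

For $y\in x+V^+$, the variable $W(y)$ is dominated by a gamma variable with bounded shape and scale $2(w+1)$. A union bound over $O(e^{2w})$ sites finishes the proof. ∎

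**Lemma 4.** $P(d_j^x<-Kf_j\text{ for some }x\in D\text{ and }j)\to0$ as $K\to\infty$, uniformly in $N$.

*Proof.* By (2.4) and the same moment formulas, $Ee^{X_j^x/(j+C')}\le Cj^C$ for a suitable $C'$. There are $O(e^{2j})$ relevant tiles at scale $j$. Markov's inequality bounds the probability by $C\sum_jj^Ce^{-cKf_j}$. ∎

## 3. Two Gaussian lemmas

**Lemma 5.** For a standard Gaussian random walk $S$ from $0$, and $y\ge0$,
$$P(S_i\ge-y-Ki^\gamma\text{ for }i\le p)\le C_K(1+y)p^{-1/2}.$$

*Proof.* Let $\tau$ be the first violation, and let $A=\max_{i\le p}\sqrt i\,P(\tau>i)$. Gaussian overshoots have bounded conditional mean. Harris's inequality and optional stopping give, for $i\le p$,
$$c\sqrt i\,P(\tau>i)\le E[S_i^+;\tau>i]\le y+C+KE(\tau\wedge p)^\gamma\le y+C_K(1+A)^{2\gamma}.$$
Since $2\gamma<1$, this implies $A\le C_K(1+y)$. ∎

Let $\beta$ be a Brownian motion from $0$. Let $\psi^\infty$ be an independent centered Gaussian field with covariance $a(y)\vee a(z)-a(y-z)$. Section 4.1 exhibits this kernel as a limit of covariances.

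For a bounded function $\kappa$ on $\mathbb Z^2$, put
$$\mathcal A_s(\kappa)=\{\psi^\infty(y)-\beta_{a(y)}-2a(y)\le\kappa(y)\text{ whenever }0<a(y)\le s\}$$
and $\mathfrak m_s(\kappa)=E[\beta_s^+;\mathcal A_s(\kappa)]$.

The field $\beta_{a(y)}-\psi^\infty(y)$ is the GFF on $\mathbb Z^2$ pinned at $0$. By [3, Theorem 2.4], the probability that this field plus $2a$ is nonnegative on $\{|y|\le r\}$ is asymptotic to a positive multiple of $(\log r)^{-1/2}$. Thus
$$P(\mathcal A_s(0))\le Cs^{-1/2}.\tag{3.1}$$
This is the only result on GFF extremes that we use.

**Lemma 6.**

1. $P(\mathcal A_s(\kappa))\le Cs^{-1/2}$, and $\mathfrak m_s(\kappa)$ converges to some $\mathfrak m(\kappa)\in(0,\infty)$.
2. For each $K>0$, $\mathfrak m(-K1_{\{|y|>r\}})\to\mathfrak m(0)$ as $r\to\infty$.
3. $|\mathfrak m_s(\kappa+\epsilon)-\mathfrak m_s(\kappa)|\le C|\epsilon|\sqrt s$ for constants $|\epsilon|\le1$.

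*Proof.* Start Brownian motion at $y>0$. Let $\tau$ be its hitting time of the curve $t^\gamma$, and $\tau_0\ge\tau$ its hitting time of $0$. Optional stopping gives
$$E_y[\beta_t;\tau>t]\ge y-E_y\tau_0^\gamma=y-Cy^{2\gamma}.\tag{3.2}$$
Also $E_y[\beta_t^2;\tau_0>t]\le Cy\sqrt t$ for $t\ge y^2$. By Cauchy–Schwarz, $\liminf_t\sqrt t\,P_y(\tau>t)\ge cy$ for all $y$ above some $y_0$.

Let $\Omega_s$ be the event that $\psi^\infty\le2a+a^\gamma-\|\kappa\|_\infty$ on $\{a>s\}$. Since $\operatorname{Var}\psi^\infty(y)=a(y)$, a union bound gives $P(\Omega_s^c)\le Ce^{-s^\gamma}$. On $\mathcal A_s\cap\Omega_s$, the event $\mathcal A_{s'}$ holds provided $\beta_{s+t}\ge s^\gamma+t^\gamma$ for $t\le s'-s$. Consequently
$$\liminf_{s'}\mathfrak m_{s'}\ge cR_s,\qquad\liminf_{s'}\sqrt{s'}P(\mathcal A_{s'})\ge cR_s,\tag{3.3}$$
where $R_s=E[\beta_s-s^\gamma;\ \beta_s\ge s^\gamma+y_0,\ \mathcal A_s\cap\Omega_s]$. We have $R_s>0$ once $P(\Omega_s)>0$.

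Log-concavity of Gaussian measure gives $P(\mathcal A_s(K))P(\mathcal A_s(-K))\le P(\mathcal A_s(0))^2$. With (3.1) and (3.3), this proves the probability bound in part 1.

That bound implies $E[1+s^\gamma+|\beta_s|^{2\gamma};\mathcal A_s]\to0$. Hence $R_s=\mathfrak m_s-o(1)$, and (3.3) shows that $\mathfrak m_s$ is bounded. Likewise, (3.2) gives
$$\inf_{s'\ge s}\mathfrak m_{s'}(\kappa)\ge\mathfrak m_s(\kappa)-o(1),$$
uniformly for $\|\kappa\|_\infty\le K$. This proves convergence. It also proves part 2, since $\mathfrak m_s(-K1_{\{|y|>r\}})=\mathfrak m_s(0)$ for large $r$.

For part 3, shift $\beta_t$ by $\epsilon\min(t,1)$ and use the Cameron–Martin formula. This works because $a\ge\pi/2$ off the origin. ∎

## 4. The spine

Fix a window $(B,x)$ with an admissible index $m\le w+1$, and suppose $|u-2n^2|\le Cn\log n$. Write
$$L=L^B,\quad g=G_B(x,\cdot),\quad T=g(x),\quad b=n-T,\quad s_j=j-b,\quad v=\sqrt{2u}.$$
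Then $|b|\le m+C$. For $j\ge m$ we have $1\le s_j\le j+C$, and $g=s_j+O(1)$ on the support of $\sigma_j=\sigma_j^x$.

### 4.1 Radial decomposition

Interpolate Green functions linearly along edges. For the Dirichlet inner product on the resulting cable graph,
$$(g\wedge s,g\wedge s')=s\wedge s',\qquad(g\wedge s,G_B(y,\cdot))=s\wedge g(y)\qquad(s,s'\le T).$$
The unconditioned GFF can therefore be written as
$$\phi(y)=S_{g(y)}+\psi(y),$$
where $S$ is a Brownian motion and $\psi$ is independent of $S$, with covariance $G_B(y,z)-g(y)\wedge g(z)$. This is a lattice version of the familiar circle-average decomposition.

Conditioning on $\phi(x)=v$ gives $S_s=sv/T-U(s)$, where $U$ is a Brownian bridge from $0$ to $0$ of length $T$. Write $U_j=U(s_j)$ and $\beta_s=U(T-s)$. Note that $U_{j_*}=\beta_w$. Couple these objects with $L$ by (2.2).

Let $\psi_{\rm out}$ be the restriction of $\psi$ to $\{|z-x|\ge N^{0.9}\}$. We claim that $\psi^\infty|_{V^+}$ can be realized independently of $(U,\psi_{\rm out})$ so that, outside a negligible event,
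$$\max_{y\in V^+}\Big|\frac{L(x+y)-u}{2n}-\big(\psi^\infty(y)-\beta_{a(y)}-2a(y)\big)\Big|\le n^{-1/2}.\tag{4.1}$$

On $V^+$ we have $T-g(x+y)=a(y)+O(N^{-1/2})$. The covariance of $\psi(x+\cdot)$ is that of $\psi^\infty$ up to the same error.

Each coordinate of $\psi_{\rm out}$ is represented by a function $G_B(z,\cdot)-g\wedge g(z)$. This function is harmonic in the square $Q$ of side $\sqrt N$ around $x$. Hence the projection of $\psi(x+y)$ on the span of $\psi_{\rm out}$ has variance at most the difference between the variances of $\phi(x+y)-\phi(x)$ for the unconditioned fields in $B$ and in $Q$. That difference is $O(N^{-1/3})$.

Subtract these projections. Since $|V^+|=N^{o(1)}$, coupling through square roots of covariance matrices produces $\psi^\infty$ with uniform error $N^{-c}$, outside a negligible event. Finally, $v/T=2+O(w/n)$, and outside a negligible event $|h|$ and $|\phi-v|$ are at most $w^2$ on $x+V^+$. Expanding (2.2) gives (4.1).

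From now on, $\mathcal A_w$ is defined using this $\psi^\infty$ and the bridge $\beta$.

### 4.2 Comparing the spines

Let $(Y_j)$ be any sequence satisfying (2.3) and independent of the objects above. Put
$$d_j=j-\frac{\langle L,\sigma_j\rangle+Y_j}{2j},\qquad\hat d_j=j-\frac{S_{s_j}^2}{4j},\qquad\bar U_j=2j-S_{s_j}.$$
Then
$$\hat d_j=\bar U_j-\frac{\bar U_j^2}{4j},\qquad \bar U_j-U_j=2b\Big(1-\frac{s_j}T\Big)+\frac{s_j(2n-v)}T=O(|b|+f_j).\tag{4.2}$$
By (2.2), $2\langle L,\sigma_j\rangle-S_{s_j}^2=\Delta_j^\phi-\Delta_j^h$, where
$$\Delta^h_j=\langle h^2-G^\circ_{B\setminus x},\sigma_j\rangle,\qquad\Delta_j^\phi=\langle\phi^2-G^\circ_{B\setminus x},\sigma_j\rangle-S_{s_j}^2 .$$

Both have $L^2$ norm $O(j)$. For $\Delta^h_j$ this follows from (2.4). For $\Delta^\phi_j$, write $\phi=S_{s_j}+\chi$ on the tile. The field $\chi$ has mean $O(1)$ and covariance $\log(r_j/(|y-z|\vee1))+O(1)$, and $E\chi^2-G^\circ_{B\setminus x}=O(j)$. Expanding the square gives the bound. As Gaussian polynomials of degree two, both variables satisfy the tail bound (2.3).

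Call $j$ *$\phi$-bad* if $|\Delta_j^\phi|>jf_j$ or $S_{s_j}<-j$. Call it *bad* if it is $\phi$-bad or if $\max(|\Delta_j^h|,|Y_j|)>jf_j$. Then $P(j\text{ is bad})\le Ce^{-cf_j}$. In particular, the existence of a bad index $j>w$ is negligible.

If $j$ is not bad, then $|d_j-\hat d_j|\le f_j$ and $\bar U_j\le3j$. In that case $\bar U_j\ge0$ implies $\hat d_j\ge\bar U_j/4$, and $\bar U_j\ge-Kf_j$ implies $\hat d_j\ge-C_Kf_j$.

Define two events:

* $\mathcal E_m$: the event $\mathcal A_w(K)$ holds, and $\hat d_j\ge-Kf_j$ for every $j\ge m$ that is not bad.
* $\mathcal R_p$: no $j\ge p$ is bad, $\hat d_j\ge4f_j$ for all $j\ge p$, and $U\ge0$ on $[s_p,T-w]$.

Here $K$ is any fixed constant, which we enlarge when needed. Up to a negligible event and such an enlargement, $\mathcal E_m$ holds whenever $L\le u+2nK$ on $x+V$ and $d_j\ge-Kf_j$ for all $j\ge m$.

**Proposition 7.** The following hold uniformly in $x$ and $u$.

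(i) With $C$ independent of $m$ and of the size of $B$,
$$P(\mathcal E_m)\le \frac{Cm^2}n,\qquad P(\mathcal E_m,\text{ some }j\ge m\text{ is bad})\le \frac C{mn}.$$

(ii) If $m$ is fixed, then $\lim_{p\to\infty}\limsup_N nP(\mathcal E_m\setminus\mathcal R_p)=0$.

(iii) If $m$ is fixed, then $P(\mathcal R_p\cap\mathcal A_w(-1))\ge c/n$ for all large $p$ and $N$.

*Proof.* **Step 1: the Gaussian barrier.** For $z\ge0$, let
$$\mathcal W_i=\mathcal A_w(K)\cap\{U_j\ge-z-Kf_j\text{ for all }j>i\}.$$
Let $q_{i,j}$ be the transition density of a free Gaussian walk killed below this barrier. Apply Lemma 5 to the first third of the path and to the reversed last third, and bound the density of the middle third. Since $|f_i-f_j|\le|i-j|^\gamma$,
$$q_{i,j}(y,y')\le C(y^++z+f_i)(y'^++z+f_j)(j-i)^{-3/2}.$$
Let $\nu(dy)=P(\beta_w\in dy,\mathcal A_w(K))$, computed for a free Brownian motion. Lemma 6 gives
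$$\Theta_i(y):=\int q_{i,j_*}(y,y')\,\nu(dy')\le C(1+z)(y^++z+f_i)(j_*-i)^{-3/2}.$$
Write $\mathsf p_s$ for the heat kernel. Given $U|_{[0,s_i]}$ and $\psi_{\rm out}$, the probability of $\mathcal W_i$ is $\Theta_i(U_i)/\mathsf p_{n-i}(U_i)$. If $i\le2w$ and an event $E$ is determined by these data, Cauchy–Schwarz yields
$$P(E\cap\mathcal W_i)\le C(z+i)^2P(E)^{1/2}/n.\tag{4.3}$$

**Step 2: errors in $\phi$.** For $m\le p\le w$, whether $p$ is $\phi$-bad is determined by $U|_{[0,s_{p+C}]}$ and $\psi_{\rm out}$. By (4.2), and (4.3) with $z=Cp$,
$$P\big(p\text{ is }\phi\text{-bad},\ \mathcal A_w(K),\ \hat d_j\ge-Kf_j\ \forall j>p\big)\le Cp^2e^{-cf_p}/n.\tag{4.4}$$
Define $\mathcal E_m^\phi$ like $\mathcal E_m$, but exempting only the $\phi$-bad indices. Decompose according to the last $\phi$-bad index, and use (4.3) if there is none. This gives $P(\mathcal E_m^\phi)\le Cm^2/n$.

**Step 3: the other errors.** Let $\mathcal E_m^L$ be the event that $L\le u+2nK$ on $x+V$ and $\langle L,\sigma_j\rangle\le2j(j+Kf_j)$ for all $j\ge m$.

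For $K_1$ large, the event $\{|\Delta_j^h|\le K_1jf_j\ \forall j\ge m\}$ has probability at least $1/2$. It is independent of $L$. Together with $\mathcal E_m^L$, it implies $\mathcal E_m^\phi$ with a larger $K$, up to a negligible event. Hence $P(\mathcal E_m^L)\le Cm^2/n$.

Now suppose $\mathcal E_m$ holds and $p\le w$ is the last bad index. If $p$ is $\phi$-bad, use (4.4). Otherwise its badness is caused by $(h,Y)$, which is independent of $L$, and $\mathcal E^L_{p+1}$ holds with a larger $K$, up to a negligible event. Either case has probability at most $Cp^2e^{-cf_p}/n$. Summing over $p$, and using (4.3) when no index is bad, proves (i).

**Step 4: repulsion.** Now $m$ is fixed, so $b=O(1)$. Fix $m'\ge m$. At cost $C/(m'n)$ we may assume that no $j\ge m'$ is bad. Then $\mathcal W_{m'}$ holds with $z=0$ and a larger $K$. For fixed $K_2$ and $j>m'$, Step 1 and $\nu(\mathbb R)\le Cw^{-1/2}$ give
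$$P(\mathcal W_{m'},\,U_j\le K_2f_j)\le C_{m'}\sqrt n\,f_jj^{-3/2}\min\{w^{-1/2},\,f_j^2(j_*-j)^{-3/2}\}.$$
The sum over $p\le j\le n/2$ is $O(p^{3\gamma-1/2}/n)$. The sum over $j>n/2$ is $O(w^{-1/20}/n)$, as one sees by splitting at $j_*-j=w^{2/5}$.

We may therefore assume $U_j\ge K_2f_j$ for all $j\ge p$. For large $K_2$ this gives $\hat d_j\ge4f_j$. Given the values $U_j$, the intervening bridges hit zero with total probability at most $\sum_{j\ge p}e^{-2f_jf_{j+1}}$. Let $N$, then $p$, then $m'$ tend to infinity. This proves (ii).

**Step 5: the straight barrier.** Fix $p\ge m$ and let $\kappa_N=\kappa+O(n^{-1/3})$. Define $\nu$ with $\kappa_N$ in place of $K$. For $y>0$, the reflection principle and Lemma 6 give
$$\begin{aligned}&nP\big(U\ge0\text{ on }[s_p,T-w],\ \mathcal A_w(\kappa_N)\mid U_p=y\big)\\&\quad=n\int_0^\infty\frac{\mathsf p_{j_*-p}(y-y')}{\mathsf p_{n-p}(y)}\big(1-e^{-2yy'/(j_*-p)}\big)\nu(dy')\longrightarrow2y\,\mathfrak m(\kappa).\end{aligned}\tag{4.5}$$
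The convergence is locally uniform in $y$, and the expression is at most $Cye^{y^2/n}$. With $p=m$ and $\kappa=-1$, the event in (4.5) has unconditional probability at least $c/n$ and is contained in $\mathcal E_m$. So (iii) follows from (ii). ∎

### 4.3 Sharp asymptotics

Define
$$\mathrm{Loc}_x(\kappa)=\{\ell(x+y)\le\ell(x)+2n\kappa(y)\text{ for all }y\in V\setminus0\}.$$

**Proposition 8.** Let $m$ be fixed. Suppose that $B/N$ and $x/N$ converge, the latter to a point on no rescaled tile boundary. Let $\ell=L^B+W$, where $W$ is an independent remainder whose sequence $(Y_j)_{j\ge m}$ converges in finite-dimensional distributions. Then, for $\kappa_N=\kappa+O(n^{-1/2})$,
$$nP\big(d_j\ge f_j\ \forall j\ge m,\ \mathrm{Loc}_x(\kappa_N)\big)\to\mathfrak m(\kappa)\Psi .$$
The finite constant $\Psi$ depends only on $m$ and the assumed limits, and not on $u$ or $\kappa$.

*Proof.* Fix $J>m$ and put $B'=B_J(x)$. Let $S'$ and $U'$ be the spine and bridge coupled with $L^{B'}$, and $s_j'$, $T'$ the corresponding times. Put
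$$Y_j'=Y_j+\langle L^B-L^{B'},\sigma_j\rangle .$$
This sequence is independent of the Gaussian objects for $B'$.

The field $L^B-L^{B'}$ comes from a Poisson number of excursions, with mean $u(1/T'-1/T)=O_J(1)$. Each consists of a leg in $B'$ followed by a leg in $B$. So the conclusions of Lemma 3 hold for $W+L^B-L^{B'}$ and $j\ge J$, with constants depending on $J$.

The joint cumulants of $L^B$ are sums, over orderings of the points, of
$$uT^{-2}g(y_1)G_{B\setminus x}(y_1,y_2)\cdots G_{B\setminus x}(y_{p-1},y_p)g(y_p).$$
Their averages over fixed tiles converge and are at most $p!\,C^p$. The same holds in $B'$. Hence $Y'$ converges in finite-dimensional distributions, to a limit that does not depend on $u$.

Define $d_j'=d_j=j-Y_j'/(2j)$ for $j<J$, and
$$d_j'=j-\frac{\frac12(S'_{s_j'})^2+Y_j'}{2j}\qquad(j\ge J).$$
Let $E$ be the event in the proposition, and $E'$ the same event with $d'$ in place of $d$.

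Since $Y'\ge Y$, both events imply $\mathcal E_J$ for the window $B'$ and the sequence $Y$, up to a negligible event. By Proposition 7(i), we may discard bad indices at cost $C/(Jn)$, with $C$ independent of $J$. Then $|d_j-d_j'|\le f_j$. On $E\triangle E'$ we therefore have $d_j\ge0$ for all $j\ge m$, and $d_j<2f_j$ for some $j\ge J$. Proposition 7(ii), applied in $B$, gives
$$\lim_{J\to\infty}\limsup_NnP(E\triangle E')=0.$$

Keep $J$ fixed and take $p>J$. Obtain $E''$ from $E'$ by replacing the constraints for $j>p$ with $U'\ge0$ on $[s_p',T'-w]$. Both events imply $\mathcal E_J$ for $B'$ and $Y'$, up to a negligible event, and they agree on $\mathcal R_p$. Thus $\limsup_NnP(E'\triangle E'')\to0$ as $p\to\infty$.

Finally, by (4.1) and (4.5),
$$nP(E'')\to2\mathfrak m(\kappa)\lim_NE\big[(U_p')^+;\ d_j'\ge f_j\text{ for }m\le j\le p\big].$$
The last limit exists because $S'$ and $Y'$ are independent and converge in law, and the variables $\omega_j$ exclude atoms. It depends on neither $u$ nor $\kappa$. Letting $p$ and then $J$ tend to infinity proves the claim. ∎

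## 5. Counting peaks

Fix a small $\delta>0$ and an integer $M\ge1/\delta$. The *grid* consists of the horizontal and vertical lines with coordinates $\lfloor iN/M\rfloor$, $i\in\mathbb Z$. It cuts $D$ into rectangles. Call such a rectangle a *box* if its limiting square is at distance at least $\delta$ from $0$ and from $\partial[-1,1]^2$.

The *core* $B^\circ$ of a box consists of its points at distance at least $\delta N/M$ from the grid. Define $B^+$ in the same way with distance $\delta N/(2M)$. Let $k$ be the least index with $r_k\le\delta N/(100M)$.

A *peak* is a site $x$ satisfying $\mathrm{Loc}_x(0)$. It is *good* if it lies in a core and $d_j^x\ge f_j$ for all $j\ge k$. For fixed $t<t'$, let $\mathcal N_B$ count the good peaks in $B$ with height in $(t,t']$.

**Lemma 9.** Fix $t$.

(a) $\lim_{t'\to\infty}\limsup_NP(\max\eta>t')=0$.

(b) $\limsup_NP(\eta>t\text{ somewhere outside the cores})\to0$ as $\delta\to0$, uniformly in $M\ge1/\delta$.

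(c) For fixed $\delta$, the probability that some peak in a core has height above $t$ and is not good tends to $0$ as $N\to\infty$ and then $M\to\infty$.

*Proof.* For the soup, $\ell(x)$ is gamma with shape $\theta$ and scale $G_D(x,x)$. For the walk, it is positive with probability $G_D(0,x)/G_D(x,x)$, and is then exponential with mean $G_D(x,x)$. So with probability tending to one, $\max\eta\le C\log n$ and at most $n^C$ sites have $\eta>t$.

For $x$ at macroscopic distance from $D^c$ and $|s|\le C\log n$, the density of $\eta(x)$ at $s$ is comparable to
$$nN^{-2}e^{-s}\quad\text{(soup)},\qquad nN^{-2}e^{-s}G_D(0,x)\quad\text{(walk)}.\tag{5.1}$$

By Lemma 4, we may impose $d_j^x\ge-Kf_j$ for all $x$ and $j$ at cost $\epsilon$. Condition on $\ell(x)$ and use the window $(D,x)$. A peak then satisfies $\mathcal E_m$ for a fixed $m$, up to a negligible event. Since $k\to\infty$ with $M$, Proposition 7(ii) and (5.1) prove (c).

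Similarly, Proposition 7(i) bounds the probability of a peak above $t$ in a set $A$, at macroscopic distance from $D^c$, by
$$\epsilon+C_\epsilon e^{-t}(|A|/N^2)^{1/2}+o(1).\tag{5.2}$$
For the walk we used Cauchy–Schwarz and $\sum_xG_D(0,x)^2\le CN^2$.

From any site $y$ above height $t$, repeatedly move to the highest site of $y+V$. This *ascent* ends at a peak, with high probability within distance $n^Ce^w=o(N)$. Moreover, $\ell$ is dominated by the field in $(-2N,2N)^2$, whose boundary is at macroscopic distance from $D$. Apply (5.2) to that field and to neighborhoods of width $o(N)$. Taking all of $D$ gives (a). Taking the complement of the cores, which has $O(\delta N^2)$ sites, gives (b). ∎

**Lemma 10.** For fixed $\delta,t,t'$,
$$\lim_{M\to\infty}\limsup_NE\sum_B\mathcal N_B(\mathcal N_B-1)=0.$$

*Proof.* Let $x\ne y$ lie in the same core. If both are counted, then almost surely $y-x\notin V$. Let $j$ be the least index $j\ge k$ with $10r_j\le|x-y|$, or $j_*$ if there is none. Then $|x-y|\asymp r_j$, with constants independent of $M$. With $\sigma=\sigma_j^x$,
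$$1\{d_j^x\ge f_j\}\le e^{2j-2f_j}e^{-X_j^x/j}.$$

Let $\varrho(u_1,u_2)$ be the density of $(\ell(x),\ell(y))$ under the measure $e^{-X_j^x/j}P$. This weight introduces killing at rate $\sigma/j$. Its total mass is bounded, by (2.4).

Let $\mathsf G$ be the killed Green function restricted to $\{x,y\}$. Regard $G_D$ as an operator on $L^2(\sigma)$. In that space, each of $G_D(x,\cdot)$, $G_D(y,\cdot)$ and $G_D1$ equals $j+O(1)$. The resolvent identity gives
$$\mathsf G(z,z')=G_D(z,z')-j^{-1}\big\langle G_D(z,\cdot),(1+G_D/j)^{-1}G_D(z',\cdot)\big\rangle_\sigma=G_D(z,z')-\tfrac j2+O(1).$$
So $\mathsf G$ has diagonal entries $n-j/2+O(1)$ and off-diagonal entries $j/2+O(1)$.

Put $\mathsf Q=\mathsf G^{-1}$, $\alpha=-\mathsf Q_{12}$ and $z=\alpha\sqrt{u_1u_2}$. In our range of heights, $\det\mathsf Q\le Cj/n^2$ and $z\le Cj^2$. For the soup, the bivariate gamma density, which is checked by taking Laplace transforms term by term, gives
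$$\varrho\le C(\det\mathsf Q)^\theta(u_1u_2)^{\theta-1}e^{-\mathsf Q_{11}u_1-\mathsf Q_{22}u_2}\sum_{p\ge0}\frac{z^{2p}}{p!\,\Gamma(\theta+p)}.$$
The series is at most $C(1+z)e^{2z}$.

For the walk, the trace on $\{x,y\}$ has generator $-\mathsf Q$. The probability of entering $\{x,y\}$ is $O(1/n)$, as is the rate of final escape to $D^c$. Summing over the number of jumps between $x$ and $y$ gives
$$\varrho\le Cn^{-2}\alpha\, e^{-\mathsf Q_{11}u_1-\mathsf Q_{22}u_2+2z}.$$

The entries of $\mathsf G$ sum to $2n+O(1)$. By Cauchy–Schwarz,
$$\mathsf Q_{11}u_1+\mathsf Q_{22}u_2-2z\ge\frac{(\sqrt{u_1}+\sqrt{u_2})^2}{2n+C}\ge\frac{2u_N(t)}n-C.$$
In both models, therefore, $\varrho\le Cj^CN^{-4}$. Hence
$$P\big(\eta(x),\eta(y)\in(t,t'],\ d_j^x\ge f_j\big)\le Cj^Cn^2N^{-4}e^{2j-2f_j}.$$

If $j>w$, absorb $n^2$ into $j^C$. If $j\le w$, the squares $B_{j+1}(x)$ and $B_{j+1}(y)$ are disjoint and avoid the support of $\sigma$. In each square, keep only the excursions from its center that stay in it and the loops in it that avoid the center. Given $\ell(x)$ and $\ell(y)$, these two collections and $X_j^x$ are independent.

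Discarding trajectories preserves the upper bounds required for goodness. So Proposition 7(i) supplies a factor $Cj^2/n$ for each square, which again removes $n^2$.

There are $O(N^4e^{-2j})$ pairs with a given $j$. The expectation in the lemma is thus at most $C\sum_{j\ge k}j^Ce^{-2f_j}$, which tends to zero. ∎

## 6. Proof of Theorem 1

A *crossing* starts when a trajectory first enters some $B^+$ after a visit to the grid, and ends at its next visit to the grid. Let $\Xi_N$ be the list of rescaled endpoint pairs of all crossings.

Given $\Xi_N$, the crossings are independent walks conditioned on their exit points. They are independent of the soups of loops contained in the boxes. This is the strong Markov property for the walk, and the spatial Markov property for the soup [16]. In particular, the variables $\mathcal N_B$ are conditionally independent.

The list $\Xi_N$ converges in law to a finite list $\Xi$ with no exit point at a corner. For the walk, this follows from Donsker's theorem. For the soup, the endpoint sequences of loops with $p$ crossings form a Poisson process with intensity
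$$\frac\theta p\prod_{i=1}^pH_{B_i}(z_i,z_i')H'(z_i',z_{i+1}),\qquad z_{p+1}=z_1 .$$
Here $H'$ is the hitting distribution of $\bigcup B^+$ before leaving $D$.

Write $H_B(z,\cdot)$ as a bounded, convergent density times the exit law from the center of $B$. Donsker's theorem then gives weak convergence of these intensities. Their masses are at most $Cq^p$ for some $q<1$, because from the grid the walk leaves $D$ before hitting $\bigcup B^+$ with probability bounded below. This proves the convergence of $\Xi_N$.

**Lemma 11.** Along any deterministic sequence of lists $\Xi_N$ converging to such a list $\Xi$,
$$\sum_{x\in B^\circ}P\big(\eta(x)\in(t,t'],\ d_j^x\ge f_j\ \forall j\ge k,\ \mathrm{Loc}_x(\kappa)\mid\Xi_N\big)\to\Phi_B\,\mathfrak m(\kappa)(e^{-t}-e^{-t'}).$$
Here $\Phi_B=\Phi_B(\Xi)<\infty$ does not depend on $t,t',\kappa$. Perturbing $t,t',\kappa$ by $O(n^{-1/2})$ does not change the limit.

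*Proof.* Use the window $(B,x)$. The crossing from $z_i$ to $z_i'$ hits $x$ with probability $\lambda_i/T$, where
$$\lambda_i=G_B(z_i,x)H_B(x,z_i')/H_B(z_i,z_i').$$
This quantity is bounded, and converges when $x/N$ does.

Let $I$ be the set of crossings that hit $x$. Given $I$, the variable $\ell(x)$ is gamma with shape $\theta+|I|$ and scale $T$. The probability of $I$ times the conditional density of $\eta(x)$ at $s$ is therefore
$$(1+o(1))\,nN^{-2}e^{-s-2b}\,\frac{2^{\theta+|I|-1}}{\Gamma(\theta+|I|)}\prod_{i\in I}\lambda_i,\tag{6.1}$$
with $1/\Gamma(0)=0$.

Given also $\ell(x)=u$, we have $\ell=L^B+W$ on $B^+$. The remainder consists of the soup in $B\setminus x$, two legs for each crossing in $I$, and one leg for each other crossing. Its law does not depend on $u$.

By Kac's formula, joint moments of tile averages of a leg are averages of products of Green functions and ratios of Green functions or exit probabilities. The cumulants for the soup are traces of products of Green functions. On fixed tiles, removing $x$ changes these kernels by $O(1/n)$. So all these quantities converge by Section 2, as does the centered mean of the soup. With (2.3), this gives finite-dimensional convergence of $(Y_j)$.

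Proposition 8 now applies for almost every limiting position of $x$. Multiply its conclusion by (6.1), sum over $I$, and integrate over $x/N$ and $s$. Proposition 7(i) justifies dominated convergence. ∎

**Convergence.** Put $z_B=\mathfrak m(0)\Phi_B(\Xi)$ and $Z_{\delta,M}=\sum_Bz_B$. Let
$$\mu_B=E[\mathcal N_B\mid\Xi_N],\qquad p_B=P(\mathcal N_B\ge1\mid\Xi_N).$$
By Lemma 11, $(\mu_B)_B$ converges in law to $((e^{-t}-e^{-t'})z_B)_B$. By Lemma 10, $\sum_B(\mu_B-p_B)\to0$ in $L^1$ as $N\to\infty$ and then $M\to\infty$.

Apply this to the height interval $(-s,0]$. Since $p_B\le1$, we get $\max_Bz_B\le2/(e^s-1)$ with probability tending to one. As $s$ is arbitrary, $\max_Bz_B\to0$ in probability as $M\to\infty$.

The conditional probability that all $\mathcal N_B$ vanish is $\prod_B(1-p_B)$. This differs from $\exp(-\sum_Bp_B)$ by at most $C\max_Bp_B$. Combine this with Lemma 9, and remove $t'$ using the bound $|e^{-z\alpha}-e^{-z\alpha'}|\le|\log(\alpha/\alpha')|$. We obtain
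$$\lim_{\delta\to0}\limsup_{M\to\infty}\limsup_{N\to\infty}\big|P(\max\eta\le t)-E\exp(-Z_{\delta,M}e^{-t})\big|=0.\tag{6.2}$$

The first term does not depend on $\delta$ or $M$, and the second does not depend on $N$. Hence $P(\max\eta\le t)$ has a limit $F(t)$. Taking a subsequential limit $Z_\theta\in[0,\infty]$ of the $Z_{\delta,M}$ along a diagonal sequence gives $F(t)=E\exp(-Z_\theta e^{-t})$. Lemma 9(a) shows that $Z_\theta<\infty$ almost surely.

**Positivity.** Let $q=P(Z_\theta=0)=F(-\infty)$. Fix $\delta$, a large $M$, and one box $B$. Proposition 7(iii) in $D$, together with (4.1) and (5.1), gives $E\mathcal N_B\ge c$. By Lemma 10 and the second moment inequality, $P(\mathcal N_B>0)\ge c'$. Thus $q<1$.

On the other hand, $\ell$ dominates each of two independent translated copies of the field with parameter $\lfloor N/3\rfloor$. For the soup, use two disjoint squares. For the walk, use two successive exits from squares centered at its current position. Hence $F(t)\le F(t+C)^2$, so $q\le q^2$. Therefore $q=0$. ∎

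## 7. Proof of Theorem 2

Take $\theta=0$. Let $\xi(x)$ count the visits to $x$ before leaving $D$. Define $\tilde\eta$ from $\frac\pi2\xi$ as $\eta$ is defined from $\ell$, and put $\zeta=\eta-\tilde\eta$.

Given the discrete path, the $\ell(x)$ are independent gamma variables with shapes $\xi(x)$ and scale $\pi/2$. Apply this at a maximizer $y_*$ of $\xi$, chosen as a function of the discrete path. It shows that $\max\tilde\eta$ is tight from above, and that
$$\lim_{K\to\infty}\limsup_NP\big(\tilde\eta(y_*)>t,\ \eta(y_*)\le-K\big)=0.\tag{7.1}$$

Below, limits are taken in the order $N\to\infty$, $r\to\infty$, $M\to\infty$, $\delta\to0$, $K\to\infty$.

### Localization

We claim that, with probability tending to one,

$(*)$ every site with $\eta>-K$ is within distance $r$ of a good peak with height in $(-K,K]$.

By Lemma 9, the ascent from any such site ends at such a peak $x$. By Lemma 11 and part 2 of Lemma 6, we may assume that all these peaks satisfy $\mathrm{Loc}_x(-K1_{\{|y|>r\}})$. Then the sites of $x+V$ above height $-K$ lie within distance $r$ of $x$.

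It remains to exclude the shell $x+(V^+\setminus V)$. Condition on $\ell(x)$ and use the window $(D,x)$. Outside a negligible event, each of the following is at most $w^\gamma/10$:
$$|d_{j_*}-\hat d_{j_*}|,\qquad\sup_{w\le s\le w+1}|\beta_s-\beta_w|,\qquad\max_{V^+\setminus V}(\psi^\infty-2a).$$
Goodness gives $d_{j_*}\ge w^\gamma$. By (4.2) and (4.1), $\eta\le\eta(x)-w^\gamma$ on the shell. By (5.1), the exceptional events can be summed over $x$. Induction backwards along the ascent now proves $(*)$.

### Visit counts near a peak

Choose real numbers $\lambda_y$ for $|y|\le r$, and set $\lambda_y=0$ elsewhere. Multiply each $\ell(x+y)$ by $e^{\pi\lambda_y/(2n)}$. This does not change the depths $d_j^x$. Given the discrete path, the new law has density
$$\prod_y\exp\Big(-\frac{\pi\lambda_y}{2n}\xi(x+y)+\frac2\pi\big(1-e^{-\pi\lambda_y/(2n)}\big)\ell(x+y)\Big)$$
with respect to the old one.

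When these local times are $(2+o(1))n^2$, the density equals
$$\exp\Big(\sum_y\lambda_y\zeta(x+y)-\frac\pi2|\lambda|^2+o(1)\Big).$$
Given a bounded height at $x$, this condition fails only on a negligible event, by (4.1) and Lemma 3. For local times in $[0,3n^2]$, the formula holds with $O(1)$ in place of $o(1)$.

Let $E_x$ be the event in Lemma 11, and put $\kappa^\lambda(y)=\kappa(y)+\frac\pi2(\lambda_0-\lambda_y)$. Applying that lemma to the rescaled event gives
$$\sum_{x\in B^\circ}E\big[e^{\sum_y\lambda_y\zeta(x+y)};E_x\mid\Xi_N\big]\to\Phi_B(e^{-t}-e^{-t'})\,e^{\pi|\lambda|^2/2+\pi\lambda_0}\,\mathfrak m(\kappa^\lambda).$$

This holds for all $\lambda$ and all $\kappa\le0$ supported in $\{|y|\le r\}$. Consider the conditional intensity measure, over good peaks in $B$, of
$$\Big(\eta(x),\ \big(\eta(x+y)-\eta(x),\,\zeta(x+y)\big)_{|y|\le r}\Big),$$
with the height differences valued in $[-\infty,0]$. The convergence of these transforms and distribution functions shows that, on bounded height intervals, this measure converges weakly to $\Phi_Be^{-s}ds\otimes\Pi_r$. Here $\Pi_r$ has mass $\mathfrak m(0)$ and depends only on $r$.

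The variable $\chi=\max_{|y|\le r}\tilde\eta(x+y)-\eta(x)$ is a continuous function of the second coordinate. Call a good peak *successful* if its height lies in $(-K,K]$ and $\eta(x)+\chi>t$. The conditional mean number of successful peaks in $B$ converges to
$$\Phi_B\int_{-K}^Ke^{-s}\,\Pi_r(\chi>t-s)\,ds .$$
As $r$ and $K$ increase, the integral increases to $\hat c\,\mathfrak m(0)e^{-t}$, where
$$\hat c=\mathfrak m(0)^{-1}\sup_r\int e^{\chi}\,d\Pi_r\in(0,\infty].$$

By (7.1) and $(*)$, the event $\{\max\tilde\eta>t\}$ agrees with the existence of a successful peak, up to vanishing probability. Successful peaks are good, so Lemma 10 and the argument for (6.2) apply to them. Therefore
$$P(\max\tilde\eta\le t)\to E\exp(-\hat cZ_0e^{-t}).$$
Tightness from above and $Z_0>0$ force $\hat c<\infty$. This proves (a).

### Deterministic time

Fix a large $R$ and take $N=\lceil R\sqrt m\rceil$. The walk stays in $D$ for $2m$ steps with probability close to one.

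Let $\varsigma$ be the step at which it completes $\lceil M^2/(2R^2)\rceil$ passages between distinct vertical grid lines. Each passage has conditional mean $(2+o(1))(N/M)^2$ and conditional variance $O((N/M)^4)$. Hence $\varsigma/m\to1$ in probability as $m\to\infty$ and then $M\to\infty$.

Label each crossing *early* or *late* according to whether it precedes $\varsigma$. The labels do not depend on the interiors of the crossings. So conditional independence persists given the labelled list, and that list converges by Donsker's theorem.

A site in a core is unvisited between $\varsigma$ and the exit from $D$ exactly when the set $I$ in (6.1) contains only early crossings. Restricting the sum to those $I$ changes $\Phi_B$ to some $\Phi_B'\le\Phi_B$ and leaves the preceding computations unchanged.

Let $\Lambda$ be the set of sites whose continuous local time at step $\varsigma$ exceeds $u_N(-K)$. Outside an event of small probability, $\Lambda$ lies in the cores and has bounded size, by Lemma 9, Lemma 11 and $(*)$. At step $\varsigma$ the walk is on the grid. By the strong Markov property, it then comes within distance $r$ of $\Lambda$ before leaving $D$ with probability $O(1/n)$.

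Also, (7.1) holds for the path stopped at $\varsigma$, by the same proof. Hence, up to vanishing probability, $\frac\pi2T_\varsigma^*>u_N(t)$ holds exactly when some successful peak is visited only by early crossings.

The argument for (6.2) now gives the following. For every $\epsilon>0$ and every finite set of values of $t$, we can choose the parameters and a variable $Z'\ge0$ so that, for all large $m$,
$$P(|\varsigma/m-1|>\epsilon)\le\epsilon,$$
$$\Big|P\Big(\frac{\pi T^*_\varsigma}{\log m}-\log m+2\log\log m\le t\Big)-Ee^{-Z'e^{-t}}\Big|\le\epsilon .$$
The constant shift due to $R$ has been absorbed into $Z'$.

The sequence $T_m^*$ is nondecreasing. Changing $m$ to $(1\pm\epsilon)m$ in the normalization shifts $t$ by $O(\epsilon)$, and $t\mapsto Ee^{-Z'e^{-t}}$ is $1$-Lipschitz. So the upper and lower limits of the probability in (b) are both within $C\epsilon$ of $Ee^{-Z'e^{-t}}$. The limit therefore exists and equals $Ee^{-Z_*e^{-t}}$ for some $Z_*\in[0,\infty]$.

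Finally, with probability close to one, $T_m^*$ lies between $\xi^*_{\lfloor\sqrt m/R\rfloor}$ and $\xi^*_{\lceil R\sqrt m\rceil}$. Part (a) then gives tightness on both sides, so $0<Z_*<\infty$ almost surely. ∎
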